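\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[british]{babel}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{nothm}{Theorem}
\newtheorem{noprop}[nothm]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mant}{Mant}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sh}{\mathsf{Sh}}
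\newcommand{\Fl}{\mathscr{F}\ell}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_l}
\newcommand{\Flb}{\overline{\mathbb{F}}_l}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Fs}{\mathscr{F}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\Kf}{\mathfrak{K}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Ksf}{\mathsf{K}}

\title[Mantovan's formula in individual degrees]{Mantovan's formula in individual degrees for Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

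\begin{document}

\begin{abstract}
Mantovan's formula expresses the alternating sum of the $l$-adic cohomology groups of a Shimura variety through Igusa varieties and local Shimura varieties. For a Shimura datum of Hodge type and an arbitrary prime $p\neq l$ we refine it to a canonical isomorphism in each degree, with rational or torsion coefficients, on the part of the cohomology which is very regular at $p$. At level $p^m$ this part accounts for all but a proportion $O(p^{-\delta m})$ of the cohomology. On the whole cohomology the refined formula is false. The proof rests on a stationary phase principle for sheaves on $\Bun_G$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper asks to what extent Mantovan's formula, which is an identity between alternating sums, comes from isomorphisms between individual cohomology groups. We show that for Shimura varieties of Hodge type it does so on almost all of the cohomology, at every prime $p$ and also with torsion coefficients.

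We first recall the formula. Let $(\mathsf G,\mathsf X)$ be a Shimura datum of Hodge type, of dimension $d$. Put $G=\mathsf G_{\Qp}$, and let $E$ be the completion of the reflex field at a place above $p$. The Newton strata are indexed by a finite set $B(G,\mu)$. Each $b\in B(G,\mu)$ determines a $p$-adic group $J_b$ and two spaces on which it acts:
\begin{enumerate}
\item a local Shimura variety $\Mc^b$ of infinite level and dimension $d$;
\item an Igusa variety $\Ig^b$ in characteristic $p$, of dimension $d_b=\langle2\rho,\nu_b\rangle$.
\end{enumerate}
Generalising work of Harris--Taylor \cite{HT} and Mantovan \cite{Man}, Hamacher and Kim \cite[Theorem~3 and \S6.2]{HK} proved the equality of virtual representations
\[
\sum_i(-1)^i\HH^i_c(\Sh,\Ls_\xi)=\sum_{b,a,j,k}(-1)^{a+j+k}\,
\mathcal E^a\big(\HH^j_c(\Mc^b),\HH^k_c(\Ig^b,\Ls_\xi)\big)(-d). \tag{$*$}
\]
Here $\Ls_\xi$ is an automorphic $\Qlb$-sheaf and $\mathcal E^a$ is the smooth part of $\Ext^a_{J_b}$. They assume that $p$ is odd and prime to $|\pi_1(G^{\rm der})|$, that $G$ is tame, and that the integral model satisfies two axioms.

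Igusa stacks have since made these hypotheses unnecessary. Daniels, van Hoften, Kim and Zhang construct a filtration of the cohomology complex whose graded pieces are the terms of Mantovan's formula, for Hodge type \cite[Theorem~8.5.7]{DHKZ} and for abelian type \cite{DHKZ2}. This follows work in the PEL case by Koshikawa \cite{Kos} and Hamann--Lee \cite{HL}; for intersection cohomology see \cite{CHZ}. Such a filtration gives a spectral sequence, but it does not determine the individual groups. Splittings of the filtration and concentration in a single degree have been obtained for certain groups after localising at suitably generic $L$-parameters; see \cite{HL}, \cite{YZ} and \cite{Cas}. We impose a condition directly on the representations of $G(\Qp)$, and use no information about their parameters.

Our setup is the following. The prime $p$ and the group $G$ are arbitrary, and $l\ne p$. Let $T\subset G$ be any maximal torus; it need not be elliptic or tame. Let $X\in\operatorname{Lie}T$ satisfy
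\[
|\alpha(X)|\geq R\quad\text{for every root }\alpha,
\]
where $R$ is a constant depending only on the Shimura datum and $p$. Following Howe \cite{How}, we attach to $X$ a compact open subgroup $K\subset G(\Qp)$ and its character $\theta=\psi\langle X,\log(\cdot)\rangle$. The group $K$ has radius comparable to $|\alpha(X)|^{-1/2}$ in the direction of $\alpha$. We call $(K,\theta)$ a \emph{very regular type} (Definition~\ref{def type}), and write $V^\theta$ for the $\theta$-isotypic part of a representation $V$. An irreducible representation is \emph{very regular} if it contains such a type.

The first two results are local, and hold for every reductive group and every minuscule cocharacter. Let $\Fl$ be the flag variety which receives the Hodge--Tate period map. It maps to the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve. Let $A$ be any complex of $l$-power torsion sheaves on $\Bun_G$, with coefficients as in \S\ref{ssect flag}.

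\begin{noprop}[\emph{cf.} Theorem~\ref{thm vanishing}, Corollary~\ref{cor localisation}]\label{intro loc}
The complex $\RG(\Fl,A)^\theta$ is the direct sum of contributions from small polydiscs around the finitely many $T$-fixed points of $\Fl$.
\end{noprop}

Such a polydisc usually meets several Newton strata. We prove that only the stratum through its centre contributes, and deduce the following.

\begin{nothm}[\emph{cf.} Theorem~\ref{thm local}]\label{intro local}
The Newton filtration of $\RG(\Fl,A)^\theta$ splits canonically. With torsion coefficients, $\HH^j_c(\Mc^b)^\theta$ vanishes for $j\neq d+d_b$, and $\HH^{d+d_b}_c(\Mc^b)^\theta$ is a finitely generated projective representation of $J_b$.
\end{nothm}

It follows that the $\theta$-part of every term of $(*)$ with $(a,j)\neq(0,d+d_b)$ is zero (Lemma~\ref{lem ladic}). What remains of Mantovan's functor is
\[
\Mant^\theta_b(\rho)=\Hom_{J_b}\big(\HH^{d+d_b}_c(\Mc^b)^{\theta^{-1}},\rho\big)(-d).
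\]
Fix a sufficiently small level $\Ksf^p$ away from $p$. From now on $\HH^i(\Sh,\cdot)$ is the direct limit of the geometric cohomology over all levels at $p$. Our main result is the following.

\begin{nothm}[\emph{cf.} Theorem~\ref{thm main}, Corollary~\ref{cor main}]\label{intro main}
Let $(\mathsf G,\mathsf X)$ be of Hodge type, let $p\neq l$ be any primes, and let $(K,\theta)$ be a very regular type. Let $\Ls$ be an automorphic $\Qlb$-sheaf, or the torsion local system attached to a finite representation of $\Ksf^p$. For every $i$ there is a canonical isomorphism
\[
\HH^i(\Sh,\Ls)^\theta\;\cong\bigoplus_{b\in B(G,\mu)}\Mant^\theta_b\big(\HH^{i-d+d_b}(\Ig^b,\Ls)\big).
\]
It commutes with $W_E$, with the Hecke algebra of $(K,\theta)$, and with the Hecke correspondences away from $p$. For $\Ls=\Ls_\xi$ the dual statement computes each $\HH^i_c(\Sh,\Ls_\xi)^\theta$.
\end{nothm}

Very regular representations make up almost all of the cohomology.

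\begin{noprop}[\emph{cf.} Proposition~\ref{prop density}]
There is $\delta>0$ such that, with coefficients in $\Qlb$ or $\Flb$, the irreducible constituents which are not very regular account for a proportion $O(p^{-\delta m})$ of the total dimension of the cohomology at principal level $p^m$.
\end{noprop}

One would like to have Theorem~\ref{intro main} on the whole cohomology. This is false: it fails at the Steinberg representation for the modular curve (Example~\ref{exa failure}). So the lower bound on the $|\alpha(X)|$ cannot be dropped. We do not determine the best values of $R$ and $\delta$.

Several ideas in the proof have precedents. That cohomology of the Lubin--Tate tower is found near CM points goes back to Weinstein \cite{Wei} and Boyarchenko--Weinstein \cite{BW}; see also \cite{Tak}, and \cite{IW} for the related smoothness of infinite level spaces away from points with extra endomorphisms. Our lattices have the shape of those of Yu \cite{Yu}. The approximation in \S\ref{ssect small} is a quantitative form of the argument of Kedlaya--Liu \cite{KL} for the openness of the \'etale locus. Lemma~\ref{lem dilation} is an argument from the theory of covers \cite{BK}, and its use on Schubert varieties resembles the dynamical arguments of \cite{BP}.

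The paper is organised as follows. Section~\ref{sect review} collects what we need about $\Bun_G$ and period rings, and Section~\ref{sect types} introduces very regular types. Proposition~\ref{intro loc} is proved in Section~\ref{sect localisation} and Theorem~\ref{intro local} in Section~\ref{sect newton}. Shimura varieties enter only in Section~\ref{sect global}.

\section{Review of sheaves on $\Bun_G$ and of period rings}\label{sect review}

In Sections~\ref{sect review}--\ref{sect newton}, $G$ is a connected reductive group over $\Qp$ which is not a torus, and $\gf$ is its Lie algebra. We fix a minuscule cocharacter $\mu$ with reflex field $E$, and let $C$ be the completed algebraic closure of $E$. We also fix a character $\psi\colon\Qp\to\overline{\mathbb Z}_l^\times$ with kernel $\Zp$.

The coefficient ring is $\Lambda=\Oc/l^r$. Here $\Oc$ is the ring of integers of a finite extension of $\mathbb Q_l$ which contains the values of the character $\theta$ under consideration.

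\subsection{The flag variety and local Shimura varieties}\label{ssect flag}
We use the \'etale cohomology of diamonds \cite{Sch17} and the results of \cite{FS}. Let $\Gr$ be the $B^+_{\rm dR}$-affine Grassmannian of $G$ over $C$, with base point $o$, and let $t$ be Fontaine's element. The Schubert variety $\Fl$ through $\mu(t)o$ is the diamond of a flag variety of $G_C$. Let $d$ be its dimension.

For $x\in\Fl$ let $\nf_x$ be the Lie algebra of the unipotent radical of the stabiliser of $x$. For $x=\mu(t)o$ it is the weight $-1$ space of $\mu$. The map $x\mapsto\nf_x$ is a closed immersion into a Grassmannian.

By a \emph{subset} of $\Fl$ we mean a locally closed subset of the Berkovich space. We regard it as a partially proper subdiamond, so that $\RG_c$ satisfies excision.

Modifying the trivial bundle gives a map $q\colon\Fl\to\Bun_G$, and $B(G,\mu)$ denotes its image. Let $i_b$ be the inclusion of the stratum $b$, and let $J_b$ be the group of $\Qp$-points of the $\sigma$-centraliser of $b$. The category $D(\Bun_G)=D_{\textup{\'et}}(\Bun_G,\Lambda)$ is the same over $\overline{\mathbb F}_p$ and over $C$. On the stratum $b$ it is the derived category $D(J_b)$ of smooth representations \cite[\S V.2]{FS}.

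For $A\in D(\Bun_G)$ we also write $A$ for $q^*A$. Up to shift and twist, $\RG(\Fl,A)$ is the stalk at the trivial bundle of a Hecke operator applied to $A$. In particular it carries an action of $G(\Qp)\times W_E$, functorially in $A$. The fibre of $q$ over the bundle $b$ is $\Mc^b$.

Let $K\subset G(\Qp)$ be an open pro-$p$ subgroup and $\theta\colon K\to\Lambda^\times$ a smooth character. For a $K$-stable open subset $D\subset\Fl$ put
\[
P_b(D,\theta)=\RG_c(\Mc^b\times_{\Fl}D,\Lambda)^\theta\in D(J_b).
\]

\begin{lem}\label{lem formulas}
The object $P_b(\Fl,\theta)$ is compact. There is a character $\delta_b$ of $J_b$ such that for $\rho\in D(J_b)$
\begin{align}
\RG(D,i_{b*}\rho)^\theta&\cong\RHom_{J_b}\big(P_b(D,\theta^{-1}),\rho\big)(-d)[-2d],\label{eq hom}\\
\RG_c(D,i_{b!}\rho)^\theta&\cong P_b(D,\theta)\otimes^{\rm L}_{J_b}(\rho\otimes\delta_b)[2d_b].\label{eq tensor}
\end{align}
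For $D=\Fl$ the isomorphism \eqref{eq hom} commutes with $W_E$ and with Hecke operators.
\end{lem}

\begin{proof}
Compactness is \cite[Theorem~IX.3.1]{FS}. The two formulas are standard; compare \cite[\S IX.3]{FS} and \cite[\S7]{Kos}. The map $q\colon[D/K]\to\Bun_G$ is cohomologically smooth with dualising complex $\Lambda(d)[2d]$, and $i_b^*q_!\theta=P_b(D,\theta^{-1})$ by base change. Adjunction gives \eqref{eq hom}. The projection formula gives \eqref{eq tensor}, because the compactly supported cohomology of the stratum $b$ is the homology of $J_b$, twisted by a character and shifted by $2d_b$.
\end{proof}

\subsection{Period rings}\label{ssect periods}
Let $C'$ be a complete algebraically closed extension of $C$, with $|p|=p^{-1}$. \emph{All bounds below are independent of $C'$.} We refer to \cite{FF} for the following rings.

Consider the Gauss norms $|\sum p^i[a_i]|_r=\max p^{-i}|a_i|^r$ on $W(O_{C'}^\flat)[1/p[p^\flat]]$, and put $r_0=3/4$. Let $\Bb'$ be the completion for $|\cdot|=|\cdot|_{r_0}$. Let $\Bb$ be the completion for the maximum of $|\cdot|_{r_0}$ and $|\cdot|_{pr_0}$. The identity and the Frobenius induce two maps $\iota,\varphi\colon\Bb\to\Bb'$, and both make $t$ invertible. The norm of $\Bb$ extends to $\Bb[1/t]$ by
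\[
|f|=\max(|\iota f|,|\varphi f|).
\]
Fontaine's map $\ev\colon\Bb\to C'$ is contractive with kernel $t\Bb$, and $\Bb[1/t]\cap B_{\rm dR}^+=\Bb$. For $f\in t^{-1}\Bb$ put $\res f=\ev(tf)$.

The equaliser of $\iota$ and $\varphi$ is $\Qp$ on $\Bb$, it is $t^{-1}B^{\varphi=p}$ on $t^{-1}\Bb$, and it is $B_e$ on $\Bb[1/t]$. As a map of v-sheaves, $\res\colon t^{-1}B^{\varphi=p}\to\mathbb A^1$ is a $\Qp$-torsor. Let $\Ls_\psi$ be the rank one local system obtained from it through $\psi$. Put
\[
\bfr=\{f\in t^{-1}B^{\varphi=p}:|f|<p\},\qquad\Delta=\res(\bfr).
\]
Then $\bfr\cap\Qp=\Zp$. Strict inequalities between Gauss norms define open conditions in families, since the norms vary continuously on the Berkovich space of the base.

\begin{lem}\label{lem periods}
\begin{enumerate}
\item Every $z\in C'$ has a lift to $\Bb$ of norm at most $p|z|$.
\item Every $w\in\Bb'$ equals $\iota f-\varphi f$ for some $f\in\Bb$ with $|f|\le|w|$.
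\item The space $\bfr$ is connected, and $\Delta$ is an open disc around $0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Multiply $z$ by a power of $p$ so that $p^{-1}<|z|\le1$, and take a Teichm\"uller lift.

(2) By successive approximation it suffices to treat $w=[a]$ up to an error of norm at most $p^{-1}|w|$. Choose $z$ with $z-z^p=a$ and $\max(|z|,|z|^p)=|a|$. Then $[z]-[z^p]-[a]$ lies in $p[a]W(O_{C'}^\flat)$, so $f=[z]$ works.

(3) The map $y\mapsto\sum_{i\in\mathbb Z}p^{-i}[y^{p^i}]$ identifies the perfectoid open unit disc with $B^{\varphi=p}$. The norm of the sum is an increasing function of $|y|$, so $\bfr$ is a perfectoid open disc. Hence $\Delta$ is a bounded connected open subgroup of $\mathbb A^1$. If it contains $z$, then by connectedness it contains the Gauss point of radius $|z|$. Taking differences, it contains the closed disc of that radius.
\end{proof}

\begin{lem}\label{lem character}
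Let $N$ be a finite free $O_{C'}$-module and $\lambda\colon N\to C'$ a linear form whose image contains $p^{-1}$. Then $\RG_c(N\otimes\Delta,\lambda^*\Ls_\psi^{\pm1})=0$.
\end{lem}

\begin{proof}
We may enlarge the coefficients. Write $D=N\otimes\Delta$ and $\Ls=\lambda^*\Ls_\psi^{\pm1}$. The space $p^{-1}\bfr$ is connected, so $\Ls_\psi$ is non-constant on $p^{-1}\Delta$. Since $\lambda$ has a linear section over this disc, $\Ls$ is non-constant.

The pullback of $\Ls$ under the addition of $D$ is $\Ls\boxtimes\Ls$. Pushing forward along a projection $D\times D\to D$ shows that $\HH^i_c(D,\Ls)\otimes\Ls$ is a constant sheaf. Thus $\HH^i_c(D,\Ls)$ is killed by $\zeta-1$ for a $p$-power root of unity $\zeta\ne1$. This is a unit.
\end{proof}

\begin{lem}\label{lem lifts}
Let $H$ be a reductive group over $\Qp$, and let $y$ be a $C$-point of a flag variety of $H_C$. Every $C'$-point of this variety is of the form $\ev(k)y$ with $k\in H(\Bb)$ and $\Ad(k)^{\pm1}$ uniformly bounded.
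\end{lem}

\begin{proof}
The ring $\Bb$ is a $\breve{\mathbb Q}_p$-algebra, and $H$ has a Borel subgroup over $\breve{\mathbb Q}_p$. Let $N$ be its unipotent radical. As $H(\breve{\mathbb Q}_p)$ is Zariski dense, the flag variety is covered by finitely many open cells $\gamma N\gamma'y$ with $\gamma,\gamma'\in H(\breve{\mathbb Q}_p)$. By compactness a bounded part of $N$ suffices. We lift its points by applying Lemma~\ref{lem periods}(1) to their logarithms.
\end{proof}

\section{Very regular types}\label{sect types}

\subsection{Definition}
Fix a non-degenerate invariant symmetric form $\langle\cdot,\cdot\rangle$ on $\gf$. Let $T$ be a maximal torus, with Lie algebra $\tf$ and set of absolute roots $\Sigma$. Fix a lattice $\Lf\subset\gf$ which is the sum of its intersections with the isotypic components of $\gf$ under $T$. It defines a norm $|\cdot|$ on $\gf$.

We shall choose an integer $c_1$, then an integer $c_2$, then a number $R$, each sufficiently large in terms of the previous ones. The symbols $O(\cdot)$ and $\ll$ refer to constants which depend on $G$, $\mu$, $T$ and fixed auxiliary choices. They do not depend on $c_1$, $c_2$, $R$, $\Lambda$ or the element $X$ below. There are finitely many conjugacy classes of maximal tori, so one triple $(c_1,c_2,R)$ serves for all of them.

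Let $X\in\tf$ satisfy $|\alpha(X)|\ge R$ for all $\alpha\in\Sigma$. For $r>0$ intersect $\Sigma$ with the $\mathbb Q$-span of the roots with $|\alpha(X)|\le r$. As $r$ grows, this set jumps at numbers $R\le r_1<\dots<r_s$ and runs through Galois stable Levi subsystems
\[
\emptyset=\Sigma_0\subset\Sigma_1\subset\dots\subset\Sigma_s=\Sigma.
\]
For $\alpha\in\Sigma_i\setminus\Sigma_{i-1}$ we have $r_i\le|\alpha(X)|\ll r_i$.

Let $T=G_0\subset\dots\subset G_s=G$ be the corresponding subgroups over $\Qp$, with Lie algebras $\gf_i$. Let $\gf^{(i)}$ be the orthogonal complement of $\gf_{i-1}$ in $\gf_i$, and let $\gf^{(0)}=\tf$. Put $n_i=\lceil\frac12\log_pr_i\rceil+c_1$ for $i\geq1$, and $n_0=n_1$. For $1\le j\le s$ define
\[
L_j=\bigoplus_{i=0}^sp^{\max(n_i,n_j)}(\Lf\cap\gf^{(i)}),\qquad
L_j^\natural=\{Y\in L_j:\langle X,Y\rangle\in\Zp\},\qquad L=L_1.
\]

We have $[\gf^{(i)},\gf^{(i')}]\subset\gf^{(i')}$ for $i<i'$, and $[\gf^{(i)},\gf^{(i)}]\subset\gf_i$. The spaces $\gf^{(i)}$ are mutually orthogonal for the form $\langle X,[\cdot,\cdot]\rangle$. For $i\ge1$ the map $[X,\cdot]$ multiplies norms on $\gf^{(i)}$ by $r_i$, up to a bounded factor. Therefore
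\begin{gather}
[L,L_j]\subset p^{n_1-O(1)}L_j,\qquad\langle X,[L,L]\rangle\subset p^{2c_1-O(1)}\Zp,\label{eq brackets}\\
\{Y\in\tf^\perp:\langle X,[Y,L]\rangle\subset\Zp\}\subset p^{-2c_1-O(1)}L.\label{eq dual}
\end{gather}
Note that $n_1\to\infty$ as $R\to\infty$. In particular we may assume that
\begin{equation}\label{eq small}
[L_j,L_j]\subset p^{c_1}L_j^\natural .
\end{equation}
By the Campbell--Hausdorff formula, $K=\exp L$ is a group and $\theta(\exp Y)=\psi\langle X,Y\rangle$ is a character of it.

\begin{defn}\label{def type}
A pair $(K,\theta)=(K_X,\theta_X)$ of this form is a \emph{very regular type}.
\end{defn}

The group $K_X$ depends only on the numbers $|\alpha(X)|$. The inverse $\theta_X^{-1}=\theta_{-X}$ is again very regular.

\subsection{Dilation by an element of the torus}\label{ssect dilation}
Let $\lambda$ be a cocharacter of $T$ defined over $\Qp$, taken from a fixed finite set. Let $M$ be its centraliser. Let $U$ and $\bar U$ be the unipotent subgroups on which $\lambda$ has negative and positive weights, respectively. Then $a=\lambda(p)$ expands $U$ and contracts $\bar U$. Put $K^+=\exp(p^{-c_2}L)$.

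\begin{lem}\label{lem dilation}
There are a group $K\subset\tilde K\subset K^+$ and an extension $\tilde\theta$ of $\theta$ to $\tilde K$ with the following properties. Let $e_k$ be the idempotent of the conjugate of $(\tilde K,\tilde\theta)$ by $a^k$, and let $V$ be a smooth representation of $G(\Qp)$ over $\Flb$.
\begin{enumerate}
\item If a subspace $0\neq W\subset V^\theta$ is stable under the stabiliser of $\theta$ in $K^+$, then $e_0W\ne0$.
\item For $k\geq0$ the map $e_k\colon e_0V\to e_kV$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq brackets}, for large $R$ the group $K$ is normal in $K^+$ with abelian quotient, and
\begin{equation}\label{eq commutator}
\theta([\exp Y,\exp Y'])=\psi\langle X,[Y,Y']\rangle\qquad(Y,Y'\in p^{-c_2}L).
\end{equation}
The form $\langle X,[\cdot,\cdot]\rangle$ puts the Lie algebras $\uf$ and $\bar\uf$ in duality. Let $\uf_0\subset\uf$ be the lattice dual to $L\cap\bar\uf$, and let $\bar\uf_0\subset\bar\uf$ be dual to $L\cap\uf$. All these lattices are graded by $\lambda$. By \eqref{eq dual} we may assume that $\Ad(a)\uf_0$ and $\bar\uf_0$ lie in $p^{-c_2}L$.

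The groups $U_0=\exp\uf_0$ and $\bar U_0=\exp\bar\uf_0$ stabilise $\theta$, and $\theta$ is trivial on $K\cap U$ and on $K\cap\bar U$. We put $\tilde K=U_0K$ and extend $\theta$ trivially on $U_0$.

(1) By \eqref{eq commutator}, $\bar U_0/(K\cap\bar U)$ is the dual of the abelian group $U_0/(K\cap U)$. So $\bar U_0$ permutes the eigenspaces of $U_0$ on $W$ transitively, and the invariants are non-zero.

(2) Put $U_k=a^kU_0a^{-k}$. We have $a^k\tilde Ka^{-k}=U_k\cdot a^k(K\cap M\bar U)a^{-k}$. The second factor decreases with $k$, and the conjugated characters agree on it. Hence $e_k$ acts on $e_{k'}V$, for $k'\le k$, by averaging over $U_k$. In particular $e_k=e_k\cdots e_1$ on $e_0V$, and by conjugation it suffices to treat $k=1$.

Let $v\in e_0V$ and $u\in U_1\setminus U_0$. By \eqref{eq commutator}, $K\cap\bar U$ acts on $uv$ through a non-trivial character, so $e_0uv=0$. Thus $e_0e_1v=[U_1:U_0]^{-1}v$.
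\end{proof}

\subsection{Abundance of very regular types}\label{ssect abundance}
Fix a lattice $\Lf_0\subset\gf$ on which the exponential converges, with $[\Lf_0,\Lf_0]\subset p^2\Lf_0$. Let $\Lf_0^*$ be its dual, and put $K(n)=\exp(p^n\Lf_0)$. The coefficients here are $\Qlb$ or $\Flb$.

\begin{lem}\label{lem abundance}
There is $\delta>0$ with the following property. For all but a proportion $O(p^{-\delta m})$ of the characters $\chi$ of the abelian group $K(\lceil m/2\rceil)/K(m)$, every smooth representation which contains $\chi$ contains a very regular type.
\end{lem}

\begin{proof}
Here $c_1$, $c_2$ and $R$ are fixed, and constants may depend on them. Fix a small $\epsilon>0$ and let $m$ be large. The characters are $\psi\langle X',\log(\cdot)\rangle$ with $X'\in p^{-m}\Lf_0^*$. The discriminant is a non-zero polynomial, so the locus $|\disc|<p^{-\epsilon m}$ has volume $O(p^{-\delta m})$ in $\Lf_0^*$ for some $\delta>0$. We may therefore assume that $|\disc(p^mX')|\geq p^{-\epsilon m}$.

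Write $X'=\Ad(g)X$ with $X\in\tf$, where $T$ belongs to a finite list. We can arrange that $|\Ad(g)^{\pm1}|\le p^{O(\epsilon m)}$. Indeed, $G/T\times\tf^{\rm reg}\to\gf^{\rm rs}$ is a finite morphism of affine varieties, so the norm of $gT$ is bounded by a power of $|\disc(p^mX')|^{-1}$, up to a constant. The coset then has a representative of polynomially bounded norm \cite[\S18]{Kot}.

Now $|X|\ll p^m$ and $|\alpha(X)|=p^{m+O(\epsilon m)}$ for all $\alpha$. So $(K_X,\theta_X)$ is very regular, and all $n_i$ equal $m/2+O(\epsilon m)$. A representation $V$ containing $\chi$ contains the restriction of $\theta_X$ to some $K(n)\subset K_X$ with $n=m/2+O(\epsilon m)$. The logarithm identifies $K_X/K(n)$ with an abelian group. Hence $V$ contains a character $\psi\langle X+W,\log(\cdot)\rangle$ of $K_X$ with $|W|\le p^{m/2+O(\epsilon m)}$.

Write $W=W_0+[Y,X]$ with $W_0\in\tf$ and $|Y|\le p^{-m/2+O(\epsilon m)}$. Then $\exp Y$ normalises $K_X$. The element $\Ad(\exp(-Y))(X+W)$ differs from $X+W_0$ by a term of norm at most $p^{O(\epsilon m)}$, which pairs integrally with $L$ if $\epsilon$ is small. As $|\alpha(X+W_0)|=|\alpha(X)|$ for all $\alpha$, the representation $V$ contains the very regular type attached to $X+W_0$.
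\end{proof}

\section{Localisation at the fixed points of the torus}\label{sect localisation}

We fix a very regular type $(K,\theta)$ attached to $X\in\tf$. The idea is the following. Near a point $x\in\Fl$, the fibre of $[\Fl/K]\to\Bun_G$ is a polydisc in $\nf_x$, and on it $\theta$ becomes the local system $\Ls_\psi$ with phase $\langle X,\cdot\rangle$. The phase is stationary only when $X$ is orthogonal to $\nf_x$, that is, when $T$ fixes $x$. Since the numbers $r_j$ may have very different sizes, we treat one of them at a time.

\subsection{A filtration of the flag variety}
Each $y$ in the finite set $\Fl^T$ is $\mu_y(t)o$ for a cocharacter $\mu_y$ of $T_C$. Let $\bar\nf_y$ be the weight $1$ space of $\mu_y$. It is abelian, and $w\mapsto\exp(w)y$ identifies it with the big cell around $y$. The $T$-bundle defined by $\mu_y(t)$ comes from an isocrystal \cite[\S III.2]{FS}, so it is trivial over $\Bb$. We can therefore fix $g_y\in T(\Bb[1/t])$ with $g_y\in\mu_y(t)T(B^+_{\rm dR})$.

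Let $\Kf\subset G_C^{\rm an}$ be the affinoid subgroup with $\Kf(C')=\exp(p^{-c_2}L\otimes O_{C'})$. The closed subsets $Z_j=\Kf\cdot G_j^{\rm an}\cdot\Fl^T$ form a filtration
\[
\Kf\cdot\Fl^T=Z_0\subset Z_1\subset\dots\subset Z_s=\Fl.
\]
We write $|\cdot|_j$ and $|\cdot|_j^\natural$ for the maximum norms in bases of $L_j$ and $L_j^\natural$. We use them on $\gf$ tensored with any of our normed rings.

\begin{lem}\label{lem layer}
Let $j\ge1$ and let $x$ be a $C'$-point of $Z_j\setminus Z_{j-1}$. After enlarging $C'$ the following hold.
\begin{enumerate}
\item We have $x=\ev(k)y$ with $y\in\Fl^T$ and $k\in G(\Bb)$, where $\Ad(k)^{\pm1}$ has operator norm $O(1)$ for $|\cdot|_j$.
\item There is $v\in\nf_x$ with $|v|_j\le1$ and $|\langle X,v\rangle|\ge p$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq brackets} and successive approximation, every point of $\Kf$ is the product of some $\exp W$, with $W\in(p^{-c_2}L\cap\gf_j^\perp)\otimes O_{C'}$, and a point of $G_j$. The orbits of $G_j$ through $\Fl^T$ are flag varieties, covered by bounded parts of their big cells. Thus
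\[
x=\exp(W)\exp(w)y,\qquad y\in\Fl^T,\quad w\in\bar\nf_y\cap\gf_{j,C'},\quad|w|\ll1.
\]

(1) Lift $W$ to $\tilde W$ by Lemma~\ref{lem periods}(1), using a basis of $L$. By \eqref{eq brackets}, $\Ad(\exp\tilde W)$ is an isometry for $|\cdot|_j$. Lemma~\ref{lem lifts} gives a bounded $k'\in G_j(\Bb)$ with $\ev(k')y=\exp(w)y$; its construction shows that it is bounded on all of $\gf$. It preserves $\gf_j$ and each $\gf^{(i)}$ with $i>j$. On each of these spaces $|\cdot|_j$ is a multiple of $|\cdot|$. So $k=\exp(\tilde W)k'$ has the required property.

(2) Write $w=\sum w_\alpha E_\alpha$ in fixed root vectors. Since $\bar\nf_y$ is abelian and $x\notin Z_{j-1}$, there is $\alpha\in\Sigma_j\setminus\Sigma_{j-1}$ with $|w_\alpha|\gg p^{c_2-n_j}$. The vector $v_0=\Ad(\exp w)E_{-\alpha}$ is bounded and lies in $\nf_{\exp(w)y}\cap\gf_{j,C'}$. It satisfies
\[
\langle X,v_0\rangle=w_\alpha\,\alpha(X)\langle E_\alpha,E_{-\alpha}\rangle.
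\]
Hence a multiple $v_1$ of $v_0$ has $|v_1|_j\le1$ and
\[
|\langle X,v_1\rangle|\gg p^{c_2-2n_j}r_j\gg p^{c_2-2c_1}.
\]
So $|\langle X,v_1\rangle|\ge p$ if $c_2$ is large.

Put $v=\Ad(\exp W)v_1\in\nf_x$. Then $|v|_j\le1$. We have $\langle X,[W,v_1]\rangle=0$, because $[W,v_1]$ is orthogonal to $\gf_j$. By \eqref{eq brackets}, the higher terms of the exponential contribute at most $1$ to $|\langle X,v\rangle|$ if $R$ is large.
\end{proof}

\subsection{Isomorphisms of bundles close to the identity}\label{ssect small}
An isomorphism between the bundles $q(x')$ and $q(x)$ is the same as an element $g\in G(B_e)$ with $gx'=x$. Fix $j\geq1$ and put
\[
\Gamma=\{g\in G(B_e):\iota g=\exp Y\text{ for some }Y\in\gf\otimes\Bb'\text{ with }|Y|_j<p\}.
\]
By \eqref{eq small}, for $|Y|_j,|Y'|_j\ll1$ we have
\begin{equation}\label{eq bch}
|\log(\exp Y\exp Y')-Y-Y'|_j^\natural\ll p^{-c_1}|Y|_j|Y'|_j .
\end{equation}
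So $\Gamma$ is a group. Its intersection with $G(\Qp)$ is $K_j=\exp L_j\subset K$.

Let $x,y,k$ be as in Lemma~\ref{lem layer}, and put $g_x=kg_y$, so that $x=g_xo$. Let $\Fl'$ be the Schubert variety through $y'=g_x^{-1}o=\mu_y(t)^{-1}o$. Its big cell is $\exp(\nf_y)y'$. For $g\in G(B_{\rm dR})$ we have
\[
g^{-1}x\in\Fl\iff g_x^{-1}go\in\Fl'.
\]
The map $\Ad(g_x)$ has at most a simple pole. Its residue restricts to an isomorphism $z\mapsto v(z)$ from $\nf_y$ to $\nf_x$, and $|z|_j\ll|v(z)|_j\ll|z|_j$.

\begin{prop}\label{prop fibre}
The following statements hold for points with values in any complete algebraically closed extension of $C'$.
\begin{enumerate}
\item Let $g\in\Gamma$ with $g^{-1}x\in\Fl$. Then $g^{-1}x\in\Kf x$, and $go=g_x\exp(z)y'$ for a unique $z\in\nf_y$. There is $f\in L_j\otimes\bfr$ with
\[
\res f=v(z),\qquad|\log\iota g-\iota f|_j^\natural\le1.
\]
\item Conversely, let $z\in\nf_y$ with $v(z)\in L_j\otimes\Delta$. Then $g_x\exp(z)y'=go$ for some $g\in\Gamma$.
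\end{enumerate}
\end{prop}

\begin{proof}
We start with a construction used in both parts. Let $z\in\nf_y$ with $|z|_j\ll1$. Lift it to $\tilde z\in\gf\otimes\Bb$ with $|\tilde z|_j\ll1$, and put
\[
\eta=\Ad(g_x)\tilde z\in\gf\otimes t^{-1}\Bb,\qquad
\exp\eta=g_x\exp(\tilde z)g_x^{-1}\in G(\Bb[1/t]).
\]
Then $|\eta|_j\ll1$ and $\res\eta=v(z)$. The element $\exp\eta$ fixes $x$ and sends $o$ to $g_x\exp(z)y'$.

(1) We first show that $z$ exists and satisfies $|z|_j\ll1$. If $h\in G(\Bb[1/t])$ and $ho\in\Fl'$, then the nilradical attached to $ho$ is the image of $\res\Ad(h)$, a linear map of rank $d$. Apply this to $h=g_y^{-1}g'$, where $\Ad(g')$ is close to $1$ and $g_y^{-1}g'o\in\Fl'$. The map $\res$ is bounded, and the nilradical embeds $\Fl'$ into a Grassmannian. It follows that $g_y^{-1}g'o=\exp(z(g'))y'$ for some $z(g')\in\nf_y$, and that for two such elements
\begin{equation}\label{eq lipschitz}
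|z(g')-z(g'')|\ll|\Ad(g')-\Ad(g'')|.
\end{equation}

Take $g'=k^{-1}gk$, so that $g_y^{-1}g'o=g_x^{-1}go$, and put $z=z(g')$. The logarithms of $\iota g'$ and $\varphi g'$ have norm $O(1)$ for $|\cdot|_j$. Comparing with $g''=1$ gives $|z|\ll p^{-n_j}$.

For $i>j$ fix a $\Qp$-point $\gamma$ of the centre of $G_{i-1}$ with $\alpha(\gamma)\ne1$ for all $\alpha\notin\Sigma_{i-1}$. Take $g''=\gamma g'\gamma^{-1}$. Then $z(g'')=\Ad(\gamma)z$, and the right hand side of \eqref{eq lipschitz} is $O(p^{-n_i})$. So the component of $z$ in $\gf^{(i)}$ is $O(p^{-n_i})$. This proves $|z|_j\ll1$.

Now $h=(\exp\eta)^{-1}g$ fixes $o$, so it lies in $G(\Bb)$. By \eqref{eq bch}, applied after $\iota$ and after $\varphi$, we have $h=\exp\zeta$ with $\zeta\in\gf\otimes\Bb$ and $|\zeta|_j\ll1$. Therefore $g^{-1}x=\exp(-\ev\zeta)x$ lies in $\Kf x$ if $c_2$ is large.

Put $f_0=\eta+\zeta$. By \eqref{eq bch}, both $\iota f_0$ and $\varphi f_0$ differ from $\log\iota g=\log\varphi g$ by $O(p^{-c_1})$ for $|\cdot|^\natural_j$. By Lemma~\ref{lem periods}(2) we can change $f_0$ by an element of $\gf\otimes\Bb$ of this size to obtain $f$ with $\iota f=\varphi f$. For large $c_1$ this $f$ has the stated properties.

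(2) Choose $f\in L_j\otimes\bfr$ with residue $v(z)$. Then $|z|_j\ll1$, and $f-\eta$ has no pole. Put $g_1=\exp(\eta)\exp(f-\eta)$. By \eqref{eq bch} we have $\iota(g_1)^{-1}\varphi(g_1)=\exp w_1$ with $|w_1|^\natural_j\ll p^{-c_1}$.

Choose $\zeta_1\in\gf\otimes\Bb$ with $\iota\zeta_1-\varphi\zeta_1=w_1$ and $|\zeta_1|_j^\natural\le|w_1|_j^\natural$. For $g_2=g_1\exp\zeta_1$ the corresponding error satisfies $|w_2|_j^\natural\le(|w_1|_j^\natural)^2$. Iterating, we obtain in the limit $g\in\exp(\eta)G(\Bb)$ with $\iota g=\varphi g$ and $|\log\iota g-\iota f|_j^\natural\le1$. So $g\in\Gamma$ and $go=g_x\exp(z)y'$.
\end{proof}

\subsection{Vanishing away from the fixed points}

\begin{thm}\label{thm vanishing}
Let $Z\subset\Fl$ be a $\Kf$-stable subset which does not meet $\Kf\cdot\Fl^T$. Then $\RG_c(Z,A)^\theta=0$ for every $A\in D(\Bun_G)$.
\end{thm}

\begin{proof}
By excision we may assume that $Z\subset Z_j\setminus Z_{j-1}$ for some $j\ge1$. We show that already the isotypic part for the restriction of $\theta$ to $K_j$ vanishes. Consider
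\[
\Rc=\{(x,g):x\in Z,\ g\in\Gamma,\ g^{-1}x\in\Fl\},
\]
where the condition $g\in\Gamma$ is imposed at all geometric points of rank one. Put $\pr_1(x,g)=x$ and $\pr_2(x,g)=g^{-1}x$.

By Proposition~\ref{prop fibre}(1), $\pr_2$ takes values in $Z$. So $\Rc$ is a partially proper open subspace of $Z\times_{\Bun_G}Z$, and the involution $(x,g)\mapsto(g^{-1}x,g^{-1})$ exchanges the two projections. The group $K_j\times K_j$ acts by $(x,g)\mapsto(k_1x,k_1gk_2^{-1})$, and $\pr_1^*A\cong\pr_2^*A$ equivariantly.

The pairs $(x,w)$ with $x\in Z$ and $w\in g_x\Fl'$ form a family of flag varieties over $Z$, independent of the choice of representatives $g_x$. Over the open locus where $w$ defines the trivial bundle, the elements $g\in G(B_e)$ with $go=w$ form a $G(\Qp)$-torsor \cite[Theorem~III.2.4]{FS}. Since $\Gamma\cap G(\Qp)=K_j$, the quotient $\Rc/(1\times K_j)$ is an open subspace of this family. By Proposition~\ref{prop fibre}, its fibre over a geometric point $x$ is the $d$-dimensional open polydisc
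\[
D=\nf_x\cap(L_j\otimes\Delta)=\big(\nf_x\cap(L_j\otimes O_{C'})\big)\otimes\Delta.
\]

Over $D$ we have two torsors: the $K_j$-torsor $\pr_1^{-1}(x)$, and the $L_j$-torsor of those $f\in L_j\otimes\bfr$ with $\res f\in\nf_x$. Let $(g,f)$ be a point of their fibre product. By Proposition~\ref{prop fibre}(1), $\log\iota g-\iota f$ is within distance $1$ of a unique class in $L_j/L_j^\natural$, for the norm $|\cdot|^\natural_j$. Distinct classes have distance at least $p$, so this class is locally constant. By \eqref{eq bch} it is equivariant for both group actions. So the two torsors induce isomorphic $L_j/L_j^\natural$-torsors.

It follows that the local system on $D$ defined by $\theta$ is the pullback of $\Ls_\psi^{\pm1}$ along $\langle X,\cdot\rangle$. By Lemmas~\ref{lem layer}(2) and~\ref{lem character}, its compactly supported cohomology vanishes.

The projections are partially proper, so the complexes $\mathrm R\pr_{i!}\Lambda$ are overconvergent and are determined by their stalks of rank one. We conclude that the $\theta$-part of $\mathrm R\pr_{1!}\Lambda$ for $1\times K_j$ is zero. By symmetry the fibres of $\Rc/(K_j\times1)$ under $\pr_2$ are also open polydiscs. So the trace map identifies the $(K_j\times1)$-invariants of $\mathrm R\pr_{2!}\Lambda$ with $\Lambda(-d)[-2d]$.

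Now consider the part of $\RG_c(\Rc,A)$ on which $K_j\times K_j$ acts through $1\boxtimes\theta$. By the projection formula for $\pr_1$ it is zero. By the projection formula for $\pr_2$ it is the $\theta|_{K_j}$-part of $\RG_c(Z,A)(-d)[-2d]$.
\end{proof}

For $y\in\Fl^T$ let $D_y\subset\bar D_y$ be the open and the closed polydisc of a fixed radius in the big cell around $y$. We take the radius so small that the $\bar D_y$ are disjoint. If $R$ is large in terms of this radius, then $\Kf$ preserves $D_y$ and $\bar D_y$. Put
\[
\Cc_y(A)=\RG_c(D_y,A)^\theta.
\]

\begin{cor}\label{cor localisation}
For every $A\in D(\Bun_G)$ the natural maps
\[
\bigoplus_{y\in\Fl^T}\Cc_y(A)\longrightarrow\RG(\Fl,A)^\theta\longrightarrow\bigoplus_{y\in\Fl^T}\RG(\bar D_y,A)^\theta
\]
are isomorphisms.
\end{cor}

\begin{proof}
Apply the theorem to $\Fl\setminus\bigcup D_y$ and to the sets $\bar D_y\setminus D_y$.
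\end{proof}

\section{The contribution of Newton strata}\label{sect newton}

\subsection{The parabolic orbit through a fixed point}
Let $y\in\Fl^T$ and let $b_y$ be its Newton stratum. Let $\lambda$ be the sum of the Galois conjugates of $\mu_y$. Define $M$, $U$, $\bar U$ and $a$ as in \S\ref{ssect dilation}, and put $P=MU$. The orbit $Py$ is an affine space bundle over the flag variety $My$. Let $u$ be its rank and let $F_y$ be the Zariski closure of $Py$.

The $M$-bundle attached to $y$ is semistable, since its Newton point is a multiple of $\lambda$. Its automorphism group is $J_{b_y}$. By \cite[Theorem~III.4.5]{FS}, on a small open polydisc $D^M\subset My$ around $y$ the family of $M$-bundles is given by a $J_{b_y}$-torsor. The quotient of this torsor by a compact open subgroup is \'etale over $D^M$. After shrinking $D^M$, the torsor therefore reduces to a compact open subgroup. Let $N_y$ be the preimage of $D^M$ in $Py$. It is an open neighbourhood of $y$ in $F_y$.

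\begin{lem}\label{lem orbit}
The set $N_y$ lies in the stratum $b=b_y$. For every smooth representation $\rho$ of $J_b$ over $\Flb$ we have $\HH^i_c(N_y,i_{b!}\rho)=0$ for $i<d-d_b$.
\end{lem}

\begin{proof}
Over $Py$ the $G$-bundle has a reduction to $P$, whose induced $M$-bundle is pulled back from $My$. Let $\nu$ be the Galois average of $\mu_y$. Over $N_y$ the vector bundle attached to $\uf$ has the slopes $-\langle\alpha,\nu\rangle>0$, where $\alpha$ runs through the roots of $U$. So the reduction is the Harder--Narasimhan reduction. Hence $N_y$ lies in the stratum $b$, and the sheaf given by $\rho$ is the pullback of a sheaf on $D^M$. That sheaf is a union of local systems with finite monodromy.

Artin vanishing for affinoids \cite[Theorem~7.3]{BM} and Poincar\'e duality show that its compactly supported cohomology on $D^M$ lies in degrees at least $\dim My$. On $N_y$ it therefore lies in degrees at least $\dim My+2u$.

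Among the roots of $U$, exactly $u$ satisfy $\langle\alpha,\mu_y\rangle=1$. Let $u'$ be the number with $\langle\alpha,\mu_y\rangle=-1$. Then $d=\dim My+u+u'$. The degree of the bundle attached to $\uf$ is $d_b=u'-u$. So $\dim My+2u=d-d_b$.
\end{proof}

We now fix the radius of the polydiscs so small that the following hold for all $y,z\in\Fl^T$.
\begin{enumerate}
\item[(a)] We have $D_y\cap F_y\subset N_y$.
\item[(b)] If $z\notin F_y$, then $\bar D_z\cap F_y=\emptyset$.
\item[(c)] If $z\in F_y$, then every neighbourhood of $F_y$ contains $a^k\bar D_z$ for large $k$.
\end{enumerate}
To arrange (c), let $\bar U_1$ be a compact neighbourhood of $1$ in $\bar U^{\rm an}$. Then $\bar U_1F_y$ is a neighbourhood of $z$. The element $a$ preserves $F_y$, and $a^k\bar U_1a^{-k}$ shrinks to $1$.

None of these choices depends on $X$. We take $R$ so large that Corollary~\ref{cor localisation} holds for this radius and for one smaller radius.

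\subsection{Restriction to the orbit}

\begin{prop}\label{prop criterion}
Let $b\in B(G,\mu)$, let $\rho$ be an admissible representation of $J_b$ over $\Flb$, and put $A=i_{b!}\rho$. If $\HH^i_c(N_y,A)=0$, then $\HH^i(\Cc_y(A))=0$.
\end{prop}

\begin{proof}
Put $V=\HH^i(\Fl,A)$ and $V_z=\HH^i(\Cc_z(A))$, so that $V^\theta=\bigoplus_zV_z$. This space is finite-dimensional by \eqref{eq tensor}, since $P_b(\Fl,\theta)$ is compact and $\rho$ is admissible. The group $K^+$ preserves the polydiscs. By Lemma~\ref{lem dilation}(1) it suffices to show that $e_0V_y=0$.

Translating Corollary~\ref{cor localisation} by $a^k$ gives $e_kV=\bigoplus_za^ke_0V_z$. The $z$-component of an element of $e_kV$ vanishes exactly when its restriction to $a^k\bar D_z$ does. Put
\[
W'=\bigoplus_{z\notin F_y}e_0V_z,\qquad W=W'\oplus e_0V_y.
\]
Every element of $W$ restricts to zero on $F_y$. For $W'$ this follows from (b). For $e_0V_y$ it follows from (a), since the restriction factors through $\HH^i_c(N_y,A)=0$.

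By continuity of \'etale cohomology \cite[Proposition~14.9]{Sch17}, the finite-dimensional space $W$ restricts to zero on a neighbourhood of $F_y$. By (c), for large $k$ it restricts to zero on $a^k\bar D_z$ for all $z\in F_y\cap\Fl^T$. These sets are stable under $a^k\tilde Ka^{-k}$, so the same is true of $e_kW$. Therefore $e_kW\subset a^kW'$. By Lemma~\ref{lem dilation}(2) we get $\dim W\le\dim W'$, and so $e_0V_y=0$.
\end{proof}

\subsection{Splitting of the Newton filtration}

\begin{thm}\label{thm local}
Let $(K,\theta)$ be a very regular type attached to the torus $T$.
\begin{enumerate}
\item For every $A\in D(\Bun_G)$ the natural maps
\[
\RG(\Fl,A)^\theta\longrightarrow\bigoplus_b\RG(\Fl,i_{b*}i_b^*A)^\theta\longleftarrow\bigoplus_b\RG(\Fl,i_{b!}i_b^*A)^\theta
\]
are isomorphisms, where $b$ runs through $B(G,\mu)$.
\item The complex $\RG_c(\Mc^b,\Lambda)^\theta$ is a finitely generated projective representation of $J_b$ placed in degree $d+d_b$. It is zero unless the stratum $b$ contains a $T$-fixed point.
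\item For every $A$ and $i$ there is an isomorphism
\[
\HH^i(\Fl,A)^\theta\cong\bigoplus_b\Mant_b^\theta\big(\HH^{i-d+d_b}(i_b^*A)\big).
\]
It is functorial in $A$, and commutes with $W_E$ and with the Hecke algebra of $(K,\theta)$.
\end{enumerate}
\end{thm}

\begin{proof}
We use the following fact twice. The top cohomology group of a non-zero compact object of $D(J_b)$ is finitely generated. Hence it has a non-zero map to an irreducible representation over $\Flb$, and such a representation is admissible \cite[II.2.8]{Vig}.

\emph{Step 1: if $b\ne b_y$, then $P_b(D_y,\theta)=0$.} Apply Corollary~\ref{cor localisation} and \eqref{eq tensor} to $\rho=C_c^\infty(J_b,\Lambda)$. This shows that $\bigoplus_yP_b(D_y,\theta)\to P_b(\Fl,\theta)$ is an isomorphism, so $P_b(D_y,\theta)$ is compact. The sheaf $i_{b!}\rho$ vanishes on $N_y$ by Lemma~\ref{lem orbit}. By Proposition~\ref{prop criterion} we get $\Cc_y(i_{b!}\rho)=0$ for all admissible $\rho$ over $\Flb$. Suppose the top cohomology of $P_b(D_y,\theta)$ had a non-zero map to an irreducible $\sigma$. Then $\rho=\sigma^\vee\otimes\delta_b^{-1}$ would contradict \eqref{eq tensor}.

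\emph{Step 2: if $b\neq b_y$, then $\Cc_y(i_{b!}\rho)=\Cc_y(i_{b*}\rho)=0$ for all $\rho\in D(J_b)$.} The first vanishing follows from Step~1 and \eqref{eq tensor}. Step~1 for $\theta^{-1}$ and \eqref{eq hom} give $\RG(D_y,i_{b*}\rho)^\theta=0$. Let $D'_y$ be the polydisc of the smaller radius. For every $A$ the composite
\[
\RG_c(D_y',A)^\theta\longrightarrow\RG(D_y,A)^\theta\longrightarrow\RG(\bar D_y',A)^\theta
\]
is an isomorphism by Theorem~\ref{thm vanishing}, and its source is isomorphic to $\Cc_y(A)$. This gives the second vanishing.

\emph{Step 3: proof of (1).} By Step~2 and excision, $\Cc_y(A)=0$ whenever $i_{b_y}^*A=0$. So $\Cc_y$ inverts every morphism which is an isomorphism on the stratum $b_y$. Together with Step~2 this shows that $\Cc_y$ inverts both $A\to\bigoplus_bi_{b*}i_b^*A$ and $i_{b!}\rho\to i_{b*}\rho$. Now sum over $y$.

\emph{Step 4: proof of (2).} The last assertion follows from Step~1. Write $P^\pm=P_b(\Fl,\theta^{\pm1})[d+d_b]$. By Step~3 and Lemma~\ref{lem formulas}, for all $\rho$ we have
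\begin{equation}\label{eq duality}
\RHom_{J_b}(P^-,\rho)(-d)\cong\RG(\Fl,i_{b!}\rho)^\theta[d-d_b]\cong P^+\otimes^{\rm L}_{J_b}(\rho\otimes\delta_b).
\end{equation}
If $\rho$ is admissible over $\Flb$, the middle term lies in degrees $\ge0$ by Lemma~\ref{lem orbit} and Proposition~\ref{prop criterion}. By the fact recalled at the start, $P^-$ lies in degrees $\le0$. The same holds for $P^+$, by symmetry.

Hence the right hand term of \eqref{eq duality} lies in degrees $\le0$ for every smooth representation $\rho$. So $\RHom_{J_b}(P^-,\rho)$ is concentrated in degree $0$ for all such $\rho$. This means that $P^-$ is a projective representation in degree $0$. It is finitely generated because it is compact. The same holds for $P^+$.

\emph{Step 5: proof of (3).} Combine the first map in (1) with \eqref{eq hom} and (2). That map is the $\theta$-part of a map of $G(\Qp)\times W_E$-complexes which is functorial in $A$. This gives the stated compatibilities.
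\end{proof}

\section{Cohomology of automorphic sheaves in individual degrees}\label{sect global}

We return to a Shimura datum $(\mathsf G,\mathsf X)$ of Hodge type with $d>0$. We normalise $\mu$ so that $\Fl$ is the target of the Hodge--Tate period map $\pi_{\rm HT}$.

\subsection{Review of the Igusa sheaf}
The perfect Igusa variety $\Ig^b$ has an action of $J_b$. Its quotients by small compact open subgroups are perfections of varieties, so its cohomology is admissible.

\begin{thm}[{\cite[Theorems~I and~IV, and \S8]{DHKZ}}]\label{thm igusa}
Let $\Ls$ be the local system attached to a finite $\Lambda$-module with a continuous action of $\Ksf^p$. There is $\Fs\in D(\Bun_G)$, functorial in $\Ls$, with
\[
\RG(\Sh,\Ls)\cong\RG(\Fl,\Fs),\qquad i_b^*\Fs\cong\RG(\Ig^b,\Ls).
\]
The first isomorphism is $G(\Qp)\times W_E$-equivariant and the second is $J_b$-equivariant. Both are compatible with the Hecke correspondences away from $p$.
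\end{thm}

Here $\Fs$ is the direct image of $\Ls$ from the Igusa stack of the good reduction locus. There is no restriction on $p$. The statement for general $\Ls$ follows from the one for constant coefficients by descent along a finite Galois cover in the prime-to-$p$ tower.

\subsection{Passage to $l$-adic coefficients}
By \cite[Theorem~IX.3.1]{FS}, the complex $P=\RG_c(\Mc^b,\Oc)^{\theta^{-1}}$ is a compact object of the derived category of smooth $\Oc[J_b]$-modules. Its reduction modulo $l^r$ is $P_b(\Fl,\theta^{-1})$. We call a smooth $\Oc[J_b]$-module admissible if its invariants under every open pro-$p$ subgroup are finitely generated over $\Oc$.

\begin{lem}\label{lem ladic}
If $\rho$ is an admissible $\Oc[J_b]$-module, then $\Ext^a_{J_b}(\HH^j(P),\rho)=0$ unless $(a,j)=(0,d+d_b)$. The same holds after extension of scalars to $\Qlb$.
\end{lem}

\begin{proof}
Finitely generated smooth $\Oc[J_b]$-modules are noetherian \cite{DHKM}. So each $\HH^j(P)$ has a resolution by finitely generated projectives. The groups in question are therefore finitely generated over $\Oc$, and their formation commutes with extension of scalars to $\Qlb$.

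Let $j\ne d+d_b$. By Theorem~\ref{thm local}(2), multiplication by $l$ is surjective on $\HH^j(P)$. It is then bijective by noetherianity, and all $\Ext^a_{J_b}(\HH^j(P),\rho)$ vanish by Nakayama's lemma.

It follows that $\RHom(\HH^{d+d_b}(P),\rho)=\RHom(P[d+d_b],\rho)$. By Theorem~\ref{thm local}(2), the derived reduction of this complex modulo $l$ lies in degrees $\le0$. By Nakayama's lemma so does the complex itself.
\end{proof}

\subsection{The product formula}

\begin{thm}\label{thm main}
Let $(K,\theta)$ be a very regular type. Let $\Ls$ be as in Theorem~\ref{thm igusa}, or an automorphic $\Qlb$-sheaf $\Ls_\xi$. For every $i$ there is a canonical isomorphism
\[
\HH^i(\Sh,\Ls)^\theta\cong\bigoplus_{b\in B(G,\mu)}\Hom_{J_b}\big(\HH^{d+d_b}_c(\Mc^b)^{\theta^{-1}},\HH^{i-d+d_b}(\Ig^b,\Ls)\big)(-d),
\]
where the cohomology of $\Mc^b$ has coefficients in $\Lambda$ or $\Qlb$, respectively. It commutes with $W_E$, with the Hecke algebra of $(K,\theta)$ and with the Hecke correspondences away from $p$.
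\end{thm}

\begin{proof}
In the torsion case apply Theorem~\ref{thm local}(3) to the sheaf $\Fs$ of Theorem~\ref{thm igusa}.

For $\Ls_\xi$ choose a $\Ksf^p$-stable $\Oc$-lattice, and let $\Ls$ be the associated sheaf. The complex $\RHom_{J_b}(P,\RG(\Ig^b,\Ls))$ is perfect over $\Oc$, since $P$ is compact and the cohomology of $\Ig^b$ is admissible. Its reductions modulo $l^r$ are the corresponding complexes for $\Ls/l^r$. The isomorphisms of Theorem~\ref{thm local}(1) and \eqref{eq hom} are compatible as $r$ varies. Taking the inverse limit of these finite groups gives
\[
\HH^i(\Sh,\Ls)^\theta\cong\bigoplus_b\HH^{i-2d}\RHom_{J_b}\big(P,\RG(\Ig^b,\Ls)\big)(-d).
\]
By Lemma~\ref{lem ladic} the summand indexed by $b$ is
\[
\Hom_{J_b}\big(\HH^{d+d_b}(P),\HH^{i-d+d_b}(\Ig^b,\Ls)\big)(-d).
\]
Now extend scalars to $\Qlb$. A Hecke correspondence away from $p$ preserves the lattice after multiplication by a power of $l$, so the equivariance follows from the torsion case.
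\end{proof}

\begin{cor}\label{cor main}
Let $(K,\theta)$ be a very regular type.
\begin{enumerate}
\item For every $i$ there is a canonical isomorphism, with the same equivariance properties,
\[
\HH^i_c(\Sh,\Ls_\xi)^\theta\cong\bigoplus_{b\in B(G,\mu)}\HH^{d+d_b}_c(\Mc^b,\Qlb)^\theta\otimes_{J_b}\HH^{d+d_b-i}(\Ig^b,\Ls_\xi^\vee)^\vee .
\]
\item If the Shimura variety is proper, both sides in Theorem~\ref{thm main} vanish for $i\ne d$. The whole $\theta$-part of the cohomology is then
\[
\HH^d(\Sh,\Ls)^\theta\cong\bigoplus_{b\in B(G,\mu)}\Mant_b^\theta\big(\HH^{d_b}(\Ig^b,\Ls)\big).
\]
\end{enumerate}
\end{cor}

The last factor in (1) is the smooth dual. By Poincar\'e duality it is $\HH_c^{i-d+d_b}(\Ig^b,\Ls_\xi)$ up to a twist by a character.

\begin{proof}
(1) Apply Poincar\'e duality to Theorem~\ref{thm main} for $\Ls_\xi^\vee$ and $\theta^{-1}$ in degree $2d-i$. If $Q$ is finitely generated and $\rho$ is admissible, the dual of $\Hom_{J_b}(Q,\rho)$ is $Q\otimes_{J_b}\rho^\vee$.

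(2) By d\'evissage we may take coefficients in a finite field. By \cite[Theorem~4.1.1]{Sch15}, the flag variety is covered by affinoids whose preimages under $\pi_{\rm HT}$ are inverse limits of affinoids of finite level, and this property passes to rational subsets. We may have chosen the polydiscs $\bar D_y$ to be such subsets. Then $\HH^i(\bar D_y,\Fs)=0$ for $i>d$ by Artin vanishing \cite[Theorem~7.3]{BM}. Corollary~\ref{cor localisation} gives the vanishing for $i>d$, and Poincar\'e duality gives it for $i<d$.
\end{proof}

\begin{rmk}
Theorem~\ref{thm local} holds for every sheaf on $\Bun_G$. With torsion coefficients it therefore refines in the same way the product formula for abelian type in \cite{DHKZ2} and the one for intersection cohomology in \cite{CHZ}. The cohomology of $\Ig^b$ is then replaced by the stalks of the sheaves constructed there.
\end{rmk}

\subsection{The range of the formula}
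Let $\Ls\neq0$ be a local system as above, over $\Qlb$ or $\Flb$. With the groups $K(m)$ of \S\ref{ssect abundance}, put
\[
h_m=\sum_i\dim\HH^i(\Sh,\Ls)^{K(m)}.
\]
The composition factors of these Hecke modules are the spaces $\pi^{K(m)}$ for irreducible subquotients $\pi$ of the cohomology. Let $h'_m$ be the total dimension of those factors for which $\pi$ is not very regular. The multiplicity of every other $\pi$ in every degree is given by Theorem~\ref{thm main}, because an irreducible $\pi$ with $\pi^\theta\neq0$ is determined by the Hecke module $\pi^\theta$.

\begin{prop}\label{prop density}
There is $\delta>0$, depending only on $G$, such that $h'_m/h_m=O(p^{-\delta m})$ as $m\to\infty$. The implied constant may depend on the global data.
\end{prop}

\begin{proof}
Put $Q_m=K(0)/K(m)$. Let $e$ be the sum of the idempotents of the exceptional characters in Lemma~\ref{lem abundance}. If $\pi$ is not very regular, then $e$ is the identity on $\pi^{K(m)}$. So
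\[
h_m'\le\sum_i\dim e\,\HH^i(\Sh,\Ls)^{K(m)}.
\]
The complex Shimura variety of level $\Ksf^pK(m)$ is a $Q_m$-torsor over the one of level $\Ksf^pK(0)$, and the latter has the homotopy type of a finite complex. Its cohomology is therefore computed by a complex of free $Q_m$-modules whose ranks are independent of $m$. By Lemma~\ref{lem abundance}, $e$ has rank $O(p^{-\delta m}|Q_m|)$ on the regular representation. Hence $h'_m=O(p^{-\delta m}|Q_m|)$.

On the other hand, the Euler characteristic at level $\Ksf^pK(0)$ is non-zero by Harder's Gauss--Bonnet theorem \cite{Har}. It is multiplied by $|Q_m|$ in the cover, so $h_m\ge|Q_m|$.
\end{proof}

We end by showing that Theorem~\ref{thm main} does not extend to all representations, even as a statement about multiplicities.

\begin{exa}\label{exa failure}
Consider the modular curve with constant coefficients in $\Flb$ for some $l\nmid p(p^2-1)$, and take $i=0$. Every constituent of $\HH^0(\Sh)$ is a character of $\mathrm{GL}_2(\Qp)$.

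Let $b$ be the ordinary class. Then $d=d_b=1$, and the stratum $b$ of $\Fl=\mathbb P^1$ is the closed subset $\mathbb P^1(\Qp)$. The representation $\HH^0(\Ig^b)$ contains the trivial representation $\mathbf 1$. So the term of $b$ on the right hand side would contain the smooth part of $\Hom_{J_b}(\HH^2_c(\Mc^b),\mathbf 1)(-1)$. By \eqref{eq hom}, applied to trivial characters of small subgroups, this is
\[
\HH^0(\Fl,i_{b*}\mathbf 1)=C^\infty(\mathbb P^1(\Qp),\Flb).
\]
It has the Steinberg representation as a quotient. Thus the Steinberg representation occurs on the right hand side in degree $0$, but not on the left.
\end{exa}

\end{document}
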